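\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=black,citecolor=red]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\ob}{\mathfrak{o}}
\newcommand{\tm}{\widetilde{m}}
\newcommand{\del}{\partial}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\val}{val}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{alphth}{Theorem}
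\renewcommand{\thealphth}{\Alph{alphth}}
\newtheorem{alphcor}[alphth]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title[Unobstructedness of SYZ tori]{Unobstructedness of SYZ tori\\ in maximal Calabi-Yau degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the vanishing Lagrangian tori of a maximal degeneration of Calabi-Yau manifolds, the expected fibres of the SYZ fibration, are unobstructed. More precisely, their Fukaya algebras are equivalent to the classical cohomology ring of the torus, for all rank one local systems. This holds in every dimension and for every polarisation, with no symmetry assumption.

The main new ingredient concerns an arbitrary Lagrangian torus: its lowest-area obstruction is never carried by disks with contractible boundary. This yields a minimum principle for the invariant $\Psi$ of Shelukhin, Tonkonog and Vianna, which we apply along the one-dimensional strata of a minimal model.
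\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Overview}

This paper is about the Floer theory of the Lagrangian tori in the Strominger-Yau-Zaslow picture of mirror symmetry. In that picture \cite{SYZ,KS}, the mirror of a Calabi-Yau manifold near a maximal degeneration is a moduli space of Lagrangian tori with rank one local systems. A torus defines an object of the Fukaya category only if it is unobstructed, and in complex dimension at least three no dimension count rules out obstructions from disks of Maslov index zero. Constructions of the mirror by family Floer homology \cite{Fuk10,Tu,Ab,Yu20} therefore either assume some form of unobstructedness, or produce the zero locus of an obstruction ideal, which a priori could be empty. We prove that the obstructions vanish for every maximal degeneration.

Our starting point is the invariant $\Psi$ of Shelukhin, Tonkonog and Vianna \cite{STV}. They showed that it is concave along isotopies with linear flux, and proposed this as an approach to unobstructedness in the Calabi-Yau case. An early version of their paper announced a conditional result of this kind; the final version leaves the problem open.

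\subsection{Undeformed tori}
Let $(X,\omega)$ be a closed symplectic manifold of dimension $2n\ge4$, and $L\subset X$ a Lagrangian torus with an orientation and a spin structure. Let $\Lambda$ be the ring of series $\sum a_\beta q^\beta$, $a_\beta\in\R$, where $\beta\in H_2(X,L;\Z)$ is zero or has positive area, and only finitely many terms lie below any given area. It has the valuation $\val q^\beta=\omega(\beta)$ and the maximal ideal $\Lambda_+$. This is the ring $\Lambda_0^{rel}$ of \cite{STV}, with $T^{\omega(\beta)}q^\beta$ shortened to $q^\beta$. The Fukaya algebra of $L$ is a curved $A_\infty$ algebra over $\Lambda$.

\begin{dfn}
The torus $L$ is \emph{undeformed} if its Fukaya algebra is weakly homotopy equivalent to $H^*(L;\R)\otimes\Lambda$, with the cup product as the only non-zero operation.
\end{dfn}

This is a strong form of unobstructedness. Let $\rho$ be a rank one local system whose holonomies are elements of valuation zero in the Novikov field. The Fukaya algebra of $(L,\rho)$ is obtained by substituting $q^\beta=T^{\omega(\beta)}\rho(\del\beta)$. So if $L$ is undeformed, then \emph{every} pair $(L,\rho)$ has a bounding cochain, with Floer cohomology ring $H^*(T^n)$. This is the Ext algebra of a smooth point on an $n$-dimensional mirror.

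Let us recall what was known. In complex dimension two, a torus of Maslov class zero bounds no holomorphic disks for a generic almost complex structure. Solomon and Verbitsky \cite{SV} proved a statement of the same kind for holomorphic Lagrangians in hyperk\"ahler manifolds. Solomon \cite{Sol} proved unobstructedness and formality for Maslov zero tori on which an anti-symplectic involution of $X$ acts by inversion; this covers many degenerations with a real structure. Yuan \cite{Yu24} showed that the vanishing of all obstructions propagates along isotopies of graded Lagrangians. We know of no earlier result for general degenerations in dimension $n\ge 3$.

\subsection{Maximal degenerations}
Let $S$ be a smooth complex algebraic curve and $t$ a local parameter at a point $0\in S$. A \emph{maximal degeneration} is a smooth projective family $\{X_t\}$ over $S\setminus\{0\}$ of connected $n$-folds with trivial canonical bundle, whose monodromy on $H^n(X_t;\C)$ around $0$ has a Jordan block of size $n+1$.

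After a base change, the family extends over $0$ to a \emph{minimal model} $\cX$, see Section~\ref{sec:deg}. The central fibre has finitely many zero-dimensional strata, which we call \emph{vertices}. Near a vertex there are holomorphic coordinates in which $t=z_0z_1\cdots z_n$. The \emph{vanishing tori} are
\begin{equation}\label{eq:van}
T=\{|z_0|=r_0,\ \ldots,\ |z_n|=r_n\}\cap X_t,\qquad r_0\cdots r_n=|t|\neq0.
\end{equation}

\begin{alphth}[=Theorem~\ref{th:deg}]\label{th:A}
Consider a minimal model of a maximal degeneration, and a vanishing torus $T\subset X_t$ sufficiently close to a vertex. Then $T$ is undeformed with respect to every symplectic form on $X_t$ which tames the complex structure and makes $T$ Lagrangian.
\end{alphth}

The theorem also applies to a Lagrangian torus $f(T)$, where $f$ is a diffeomorphism such that $f^*\omega$ is still tame. We note that the special Lagrangian fibres in the work of Li on the metric SYZ conjecture \cite{Li23,Li26} are constructed as small perturbations of tori of the form \eqref{eq:van}.

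\begin{alphcor}[=Corollary~\ref{cor:pol}]
Let $X$ be any fibre of a polarised maximal degeneration, and $\omega$ any K\"ahler form in the class of the polarisation, for example the Ricci-flat one. Then $(X,\omega)$ contains an undeformed Lagrangian torus of Maslov class zero. Every torus Lagrangian isotopic to it is undeformed, is non-displaceable, and meets each of its transverse Hamiltonian images in at least $2^n$ points.
\end{alphcor}

\subsection{Obstructions and flux}
The flux $\ff_s\in H^1(L_0;\R)$ of a Lagrangian isotopy $\{L_s\}$ measures the areas swept by loops up to time $s$, so that the area of a class $\beta$ becomes $\omega(\beta)+\ff_s\cdot\del\beta$. As in \cite{STV}, a \emph{star-isotopy} is one for which $\ff_s$ is linear in $s$. The number $\Psi(L)\in(0,+\infty]$ is, roughly, the least area of a class which carries an obstruction.

Concavity leaves open the possibility that $\Psi$ is a finite constant. This would happen if the lowest obstruction came from a class with $\del\beta=0$. In the Maslov zero case, the mirror would then look locally like a non-commutative torus. Our main technical result excludes this, with no assumption on the first Chern class or the Maslov class.

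\begin{alphth}[=Theorem~\ref{th:slope}]\label{th:C}
Let $L$ be a Lagrangian torus in a closed symplectic manifold. If $L$ is not undeformed, then $\Psi(L)<+\infty$ and there are \emph{non-zero} classes $\gamma_1,\ldots,\gamma_l\in H_1(L;\Z)$, $l\ge1$, such that
$$\Psi(L_s)=\Psi(L)+\min_i\ \ff_s\cdot\gamma_i$$
for every Lagrangian isotopy starting at $L$ and all sufficiently small $s$.
\end{alphth}

{\it Proof idea.}
A contractible loop on a torus lifts to $\R^n$, where it can be given a centre. Moving the boundary marked point of a disk to that centre deforms the evaluation map to one which ignores the marked point, and such a map carries no homology. The difficulty is that the moduli space has corners made of smaller disks, whose boundaries need not be contractible. We handle all corners at once by embedding the Fukaya algebra into an acyclic algebra with a trace.
\smallskip

Thus $\Psi$ has no finite local minima. To deduce Theorem~\ref{th:A}, we place one torus at each vertex and connect these tori by star-isotopies along the one-dimensional strata. The $n+1$ fluxes leaving a vertex do not lie in a half-space, and we get a contradiction at the vertex where $\Psi$ is smallest. The argument needs no global fibration and no information on singular fibres.

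\subsection{Torus fibrations}
When a fibration is given, the same principle applies to its base.

\begin{alphth}[=Theorem~\ref{th:fib}]
Consider a smooth Lagrangian torus fibration on an open subset of a closed symplectic manifold, with connected base $B^\circ$. All fibres are undeformed if $B^\circ$ is polyhedral (Definition~\ref{dfn:poly}), or if the directions of the complete affine rays from some point of $B^\circ$ do not lie in a closed half-space.
\end{alphth}

\subsection{Technical remark}
We use Fukaya's de Rham model of the Fukaya algebra \cite{Fuk10}, which rests on Kuranishi structures. Theorem~\ref{th:C} does not follow from the $A_\infty$ relations alone. Its proof uses the fact that the perturbations of \cite{Fuk10} are compatible with forgetting all boundary marked points, including the last one. The properties we quote are listed in Section~\ref{sub:moduli}, and we introduce no new moduli spaces. We do not claim that the tori bound no holomorphic disks, nor that they extend to a global fibration.

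\section{Fukaya algebras of tori}

\subsection{Moduli spaces}\label{sub:moduli}
Fix a tame almost complex structure $J$ and a number $E>0$. Let $G\subset H_2(X,L;\Z)$ be the monoid generated by the classes of $J$-holomorphic disks and spheres. By Gromov compactness, the subset $G_E$ of classes of area at most $E$ is finite. For $\beta\in G_E$ let $\M_k(\beta)$ be the space of stable disks in class $\beta$ with cyclically ordered boundary marked points numbered $0,\ldots,k-1$. Here $k\ge0$ if $\beta\ne0$, and $k\ge3$ if $\beta=0$. When $\del\beta=0$, the space $\M_0(\beta)$ includes the configurations whose boundary has shrunk to a point.

Fukaya \cite{Fuk10} equips these spaces with oriented Kuranishi structures and with perturbations, namely continuous families of multisections. Differential forms can then be integrated and pushed forward along $\ev_0$, and the formulas of Stokes and Fubini hold; see also \cite{FO3K}. We normalise push-forward by $f_!(f^*a\wedge b)=a\wedge f_!b$, so that Stokes' formula for $f\colon M\to L$ reads
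\begin{equation}\label{eq:stokes}
df_!b=f_!db\pm(-1)^{|b|}(f|_{\del M})_!b,
\end{equation}
where $\pm$ depends only on dimensions. We use the following properties, established in \cite[Sections 3, 5, 7, 11--14]{Fuk10}.

\begin{enumerate}[label=(F\arabic*),leftmargin=*]
\item\label{F1} The Kuranishi structures and perturbations are invariant under cyclic permutations of the marked points. They are pulled back under the forgetful maps $\M_{k+1}(\beta)\to\M_k(\beta)$, including the case $k=0$. Hence, for dimension reasons, a form pulled back from $\M_k(\beta)$ has zero integral over $\M_{k+1}(\beta)$. The same holds when $\M_{k+1}(\beta)$ is a factor of a fibre product taken at its other marked points.

\item\label{F2} The boundary faces of $\M_{k+1}(\beta)$ are the fibre products $\M_{k'+1}(\beta')\times_L\M_{k''+1}(\beta'')$ describing disks with one boundary node. Its corners are the iterated fibre products. The perturbations respect these identifications.

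\item\label{F3} Put $m_{0,0}=0$, $m_{1,0}=d$, and otherwise
$$m_{k,\beta}(a_1,\ldots,a_k)=(-1)^{\sum_j j|a_j|}\,(\ev_0)_!\big(\ev_1^*a_1\wedge\cdots\wedge\ev_k^*a_k\big),\qquad a_j\in\Omega(L).$$
In particular $m_{2,0}(a,b)=(-1)^{|a|}a\wedge b$, and $m_{k,0}=0$ for $k\geq3$. Modulo terms of area greater than $E$, the operations $m_k=\sum q^\beta m_{k,\beta}$ satisfy
$$\sum_{i,j}(-1)^{|a_1|+\cdots+|a_i|+i}\,m_{k-j+1}(a_1,\ldots,a_i,m_j(a_{i+1},\ldots,a_{i+j}),\ldots,a_k)=0.$$
This relation is \eqref{eq:stokes}, term by term. By the formula for boundary orientations \cite[Chapter 8]{FO3}, each face in \ref{F2} contributes the corresponding quadratic term with the sign shown.

\item\label{F4} The divisor axiom holds. For a closed $1$-form $\xi$ and $b\in\Omega^{odd}(L)\otimes\Lambda_+$,
$$\sum_km_{k,\beta}(\xi+b,\ldots,\xi+b)=e^{\xi\cdot\del\beta}\sum_km_{k,\beta}(b,\ldots,b).$$

\item\label{F5} The Fukaya algebra of $L$ is a homotopy limit of these truncated algebras as $E\to\infty$. It is independent of all choices up to weak homotopy equivalence, and modulo area greater than $E$ it is equivalent to the algebra in \ref{F3}.
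\end{enumerate}

As in \cite{STV,Yu24}, we keep the classes $\beta$ as labels throughout these constructions. Our sign conventions are those of \cite{ST}, with constant signs absorbed into the orientations; the sign of the exponent in \ref{F4} will play no role. Only the parity of degrees is used. We write $m(e^b)=\sum_km_k(b,\ldots,b)$, and $m_+(e^b)=m(e^b)-db$ for the same sum without the classical differential.

\subsection{The invariant $\Psi$ for a torus}
Denote $H=H^*(L;\R)$. Since the torus is formal, its Fukaya algebra has a model on $H\otimes\Lambda$ whose reduction modulo $\Lambda_+$ is the exterior algebra \cite[Theorem~3.7]{STV}. In such a model,
$$\Psi(L)=\inf\{\val m(e^b):b\in H^{odd}\otimes\Lambda_+\}.$$
By \cite[Theorems 4.2 and 4.8]{STV}, this number is invariant under weak homotopy equivalences. It equals the least area of a class $\beta$ for which the symmetrisation of some $m_{k,\beta}$ is non-zero on odd classes. The same holds for algebras truncated at $E$, if values greater than $E$ are read as $+\infty$.

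For a torus it suffices to use classes of degree one. Consider
$$W(\xi)=\sum_km_k(\xi,\ldots,\xi)$$
as a formal power series in $\xi\in H^1(L;\R)$, and let $\val W$ be the least area that occurs in it. The next lemma is standard deformation theory; compare \cite{Sol}.

\begin{lem}\label{lem:hkr}
One has $\Psi(L)=\val W$. The torus $L$ is undeformed if and only if $\Psi(L)=+\infty$.
\end{lem}

\begin{proof}
Denote $a=\val W$. The description by symmetrised operations gives $\Psi(L)\le a$. We claim that $m$ is isomorphic to a structure $m'$ with $m'_{k,\beta}=0$ for all $k$ and all $0<\omega(\beta)<a$.

Suppose we have an isomorphism $f\colon m\to m'$, equal to the identity modulo $\Lambda_+$, such that $m'_{k,\beta}=0$ for $0<\omega(\beta)<c$, where $0<c<a$. Put $f_*\xi=\sum_k f_k(\xi,\ldots,\xi)$. The equations for an $A_\infty$ morphism give
$$m'(e^{f_*\xi})=\sum f_k(\xi,\ldots,\xi,W(\xi),\xi,\ldots,\xi),$$
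and the right hand side has valuation greater than $c$. The element $f_*\xi$ is odd, so its exterior square vanishes, and it equals $\xi$ modulo $\Lambda_+$. Taking the terms of area $c$, we get
$$\sum_km'_{k,\beta}(\xi,\ldots,\xi)=0\qquad\text{whenever }\omega(\beta)=c.$$
For such $\beta$, the $A_\infty$ relations say that $(m'_{k,\beta})_{k\ge0}$ is a Hochschild cocycle of the exterior algebra. The Hochschild-Kostant-Rosenberg map $\phi\mapsto\sum_k\phi_k(\xi,\ldots,\xi)$ is a quasi-isomorphism from the Hochschild complex to $\R[[\xi]]\otimes H$ with zero differential \cite[Section~3]{Sei}. So these cocycles are coboundaries, and a gauge transformation of area $c$ removes them. The areas which occur are discrete, so the process converges and the claim follows.

For $m'$ one has $\val m'(e^b)\ge a$ for all odd $b$, hence $\Psi(L)\ge a$. If $a=+\infty$, then $m'$ is the exterior algebra. Conversely, the exterior algebra has $\Psi=+\infty$.
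\end{proof}

\subsection{Obstruction classes}
Return to the algebra truncated at $E$. Identify $L=\R^n/\Z^n$ and view $H$ as the space of harmonic forms for the flat metric. Let $\Pi$ be the harmonic projection and $h$ the Hodge homotopy, $dh+hd=\id-\Pi$. Homological perturbation produces a model on $H\otimes\Lambda$. Its classical part is the exterior algebra, because products of harmonic forms are harmonic. In this model
\begin{equation}\label{eq:hpl}
W(\xi)=\Pi\, m_+(e^{b(\xi)}),\qquad\text{where}\quad b(\xi)=\xi-h\,m_+(e^{b(\xi)}).
\end{equation}
The second equation determines $b(\xi)$ by induction on area. Define the \emph{obstruction classes} $\ob_\beta\in H^{even}$, $\beta\in G_E$, by $W(0)=\sum\ob_\beta q^\beta$.

\begin{lem}\label{lem:ob}
One has $\Psi(L)\le E$ if and only if some $\ob_\beta$ is non-zero, and then
$$\Psi(L)=\min\{\omega(\beta):\ob_\beta\ne0\}.$$
If $E=\Psi(L)$, the element $b=b(0)\in\Omega^{odd}(L)\otimes\Lambda_+$ satisfies
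\begin{equation}\label{eq:lead}
m(e^b)=\sum_{\omega(\beta)=E}\ob_\beta\, q^\beta
\end{equation}
in the truncated de Rham model.
\end{lem}

\begin{proof}
Let $\sigma$ be the substitution $q^\beta\mapsto e^{\xi\cdot\del\beta}q^\beta$. By \ref{F4}, $m_+(e^{\xi+\sigma b})=\sigma m_+(e^b)$. Hence $b(\xi)=\xi+\sigma b(0)$ and $W(\xi)=\sum e^{\xi\cdot\del\beta}\ob_\beta q^\beta$. The first statement now follows from Lemma~\ref{lem:hkr} and \ref{F5}.

For the second, denote $F=m(e^b)$. Then \eqref{eq:hpl} gives $F=W(0)+h\,dF$. The $A_\infty$ relations give $\sum m_k(b,\ldots,b,F,b,\ldots,b)=0$, so $\val dF>\val F$ if $F\neq 0$. Thus $F$ and $W(0)$ have the same lowest-area terms.
\end{proof}

We call $\beta$ a \emph{leading class} if $\omega(\beta)=\Psi(L)$ and $\ob_\beta\neq0$.

\subsection{Changing the symplectic form}
The next proposition is an instance of Fukaya's trick \cite[Section~13]{Fuk10}. Parts (ii) and (iii) are essentially contained in \cite{Yu24} and \cite[Theorem~4.9]{STV}.

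\begin{prop}\label{prop:trick}
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item Suppose $L$ is Lagrangian for two symplectic forms taming the same $J$. If it is undeformed for one of them, it is undeformed for the other.
\item Being undeformed is invariant under Lagrangian isotopies.
\item Suppose $\Psi(L)<+\infty$, and let $L_s$ be a smooth family of Lagrangian tori with $L_0=L$, in any number of parameters. For small $s$,
$$\Psi(L_s)=\Psi(L)+\min\{\ff_s\cdot\del\beta:\beta\text{ is a leading class}\}.$$
\end{enumerate}
\end{prop}

\begin{proof}
If $\omega,\omega'$ tame $J$, then $K^{-1}\omega\le\omega'\le K\omega$ on complex lines for some $K\geq 1$. The same inequalities hold on $G$. The moduli spaces and their perturbations depend on the symplectic form only through the cutoff. So the data chosen for $(\omega,E)$ restrict to data for $(\omega',E/K)$, with the same obstruction classes. Taking $E$ large, Lemma~\ref{lem:ob} gives $\Psi_\omega(L)\le K\Psi_{\omega'}(L)$. By symmetry, (i) follows.

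Now write $L_s=f_s(L)$ for a family of diffeomorphisms with $f_0=\id$, and put $\omega_s=f_s^*\omega$. For small $s$ this form tames $J$, with $K\to1$ as $s\to0$. Hence being undeformed is locally constant in $s$, which is (ii). For (iii), take $E=2\Psi(L)$. The set $G_E$ is finite and $\omega_s(\beta)=\omega(\beta)+\ff_s\cdot\del\beta$. So for small $s$, the minimum of $\omega_s$ over the classes with $\ob_\beta\ne0$ is attained at a leading class and is less than $E/K$. By Lemma~\ref{lem:ob}, it equals $\Psi(L_s)$.
\end{proof}

\section{Disks with contractible boundary}

This section proves the following theorem.

\begin{thm}\label{th:bdry}
Let $L$ be a Lagrangian torus with $\Psi(L)<+\infty$. Then every leading class has non-zero boundary in $H_1(L;\Z)$.
\end{thm}

Throughout the section we put $E=\Psi(L)$ and set all terms of area greater than $E$ to zero. We fix a class $\alpha\in G_E$ with
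$$\omega(\alpha)=E,\qquad\del\alpha=0,$$
and must show that $\ob_\alpha=0$. We identify $L=\R^n/\Z^n$ and $H_1(L;\Z)=\Z^n$.

\subsection{A model case}
As a warm-up, suppose that there are no disks of smaller area and that $\M_0(\alpha)$ is a closed manifold of smooth disks. Then $\M_1(\alpha)$ is a circle bundle over it, and $\ob_\alpha$ is dual to $\pm(\ev_0)_*[\M_1(\alpha)]$. Boundaries of disks lift to closed loops in $\R^n$. Assign a centre in $\R^n$ to each lifted loop, continuously and $\Z^n$-equivariantly. Linear interpolation deforms $\ev_0$ to a map which factors through $\M_0(\alpha)$. That manifold has smaller dimension, so $\ob_\alpha=0$.

In general $\ob_\alpha$ is a sum over trees of disks joined by the homotopy $h$, and we need some algebra before this idea can be applied.

\subsection{An acyclic extension}
First we lift the operations to $\R^n$. Let $\widetilde\M_{k+1}(\beta)$ be the principal $\Z^n$-cover of $\M_{k+1}(\beta)$ consisting of disks with a lift $x_0\in\R^n$ of $\ev_0$. Continuing this lift along the oriented boundary gives lifts $x_1,\ldots,x_k$ of $\ev_1,\ldots,\ev_k$. Points of Kuranishi charts are also maps with boundary on $L$, so the $x_i$ are defined on the charts. They are smooth because the $\ev_i$ are.

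On $\bigoplus_{\beta\in G_E}\Omega(\R^n)q^\beta$ define $\R$-multilinear operations by $\tm_{0,0}=0$, $\tm_{1,0}=d$ and
\begin{equation}\label{eq:lift}
\tm_{k,\beta}(a_1q^{\beta_1},\ldots,a_kq^{\beta_k})=(-1)^{\sum_j j|a_j|}\,(x_0)_!\big(y_1^*a_1\wedge\cdots\wedge y_k^*a_k\big)\,q^{\beta+\beta_1+\cdots+\beta_k},
\end{equation}
where
$$y_i=x_i+\del\beta_1+\cdots+\del\beta_{i-1}.$$
So $y_i$ is the point reached by the lifted boundary if at each earlier input it makes a detour along a loop in the boundary class of that input.

These operations satisfy the $A_\infty$ relations. Indeed, consider a face on which the inputs $i+1,\ldots,i+j$ lie on a bubble of class $\beta''$. The lifted boundary enters the bubble at the point where the outer operation evaluates the output of the inner one. It leaves the bubble displaced by $\del(\beta''+\beta_{i+1}+\cdots+\beta_{i+j})$, which is the boundary class of that output. So $y_1,\ldots,y_k$ restrict on this face to the maps used in the composition of the two operations, and the proof in \ref{F3} applies unchanged.

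Next we extend the coefficients. Let $R$ be the exterior algebra on odd generators $\eta,\zeta_1,\ldots,\zeta_n$, with the differential $\delta=\del/\del\eta$. Tensor the above $A_\infty$ algebra on the left with the commutative dg algebra $(R,\delta)$. The classical differential becomes
$$D=d+\delta.$$
The Koszul rule says precisely that \eqref{eq:lift} remains valid, with $|a_j|$ the total parity and $(x_0)_!$ left $R$-linear.

Finally we take invariants. Given a principal $\Z^n$-cover $\widetilde M\to M$, let $g\in\Z^n$ act on $R\otimes\Omega(\widetilde M)$ by pull-back under the deck transformation, combined with the substitution $\eta\mapsto\eta-\sum g_i\zeta_i$. This action commutes with $d$ and $\delta$. Denote the algebra of invariants by $A(M)$, and put $A=A(L)$ for the cover $\R^n\to L$. We record two properties:
\begin{itemize}[leftmargin=*]
\item an equivariant map $y\colon\widetilde M\to\R^n$ takes $a\in A$ to an element $a(y)=y^*a\in A(M)$;
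\item for $\nu\in A(M)$, the element $\delta\nu$ does not involve $\eta$, so it descends to a form on $M$ with coefficients in the exterior algebra on the $\zeta_i$.
\end{itemize}
The operations \eqref{eq:lift} are equivariant, so they make
$$\cA=\bigoplus_{\beta\in G_E}A\,q^\beta$$
into a curved $A_\infty$ algebra over $\R$, filtered by area. Integer translations act trivially on $\Omega(L)\subset A$. Hence the truncated Fukaya algebra is a subalgebra of $\cA$.

The reason for this construction is that $\cA$ is acyclic. If $x^1,\ldots,x^n$ are the coordinates on $\R^n$, the odd element $\vartheta=\eta+\sum\zeta_ix^i$ belongs to $A$, and
$$D\vartheta=1-\kappa,\qquad\kappa=\textstyle\sum_i\zeta_i\,dx^i.$$
The element $\kappa$ is even, closed and nilpotent. Therefore
\begin{equation}\label{eq:p}
p=\vartheta\,(1-\kappa)^{-1}\in A\quad\text{satisfies}\quad Dp=1,\quad p^2=0,\quad\delta p=(1-\kappa)^{-1}.
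\end{equation}
Define $P\colon\cA\to\cA$ by
$$P(a\,q^\beta)=p\big(x+\tfrac12\del\beta\big)\,a\,q^\beta.$$
Then $DP+PD=\id$.

\begin{rmk}
Recording boundary arcs as in \eqref{eq:lift} is a rudimentary form of the loop space models of Fukaya and Irie \cite{Fuk06,Ir}. The element $\vartheta$ and the trace below are modelled on Connes' device of adjoining an odd element which implements a differential \cite{Con}.
\end{rmk}

\subsection{The trace}
Define a linear map from $\cA$ to the exterior algebra on the $\zeta_i$ by
$$\tau\Big(\sum a_\beta q^\beta\Big)=\int_L\delta a_\alpha.$$
Let $\cA_+\subset\cA$ be the part of positive area. For an odd element $u\in\cA_+$, denote
$$D_uf=\sum\tm_{k,\beta}(u,\ldots,u,f,u,\ldots,u).$$
The operator $D_u-D$ strictly increases area. The $A_\infty$ relations imply that $D_u\tm(e^u)=0$, and that $D_u^2=0$ if $\tm(e^u)=0$.

\begin{lem}\label{lem:trace}
One has $\tau\circ D=0$. Moreover, $\tau(D_uf)=0$ for all odd $u\in\cA_+$ and all even $f\in\cA$.
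\end{lem}

\begin{proof}
The first statement follows from $\delta D=-d\delta$ and Stokes' theorem on $L$.

Consider an operation \eqref{eq:lift} with $k\ge1$ and $\beta\ne0$. If its output has class $\alpha$, its trace is
$$\pm\int_{\M_{k+1}(\beta)}\delta\big(a_1(y_1)\cdots a_k(y_k)\big).$$
The integrand is pulled back under the map $(y_1,\ldots,y_k)\colon\M_{k+1}(\beta)\to(\R^n)^k/\Z^n$. This map only depends on the boundary arc from the first to the $k$th marked point, so it factors through forgetting the $0$th one. The integral vanishes by \ref{F1}.

It remains to consider $\tm_{2,0}(u,f)+\tm_{2,0}(f,u)$. Take terms $aq^{\beta_1}$ of $u$ and $a'q^{\beta_2}$ of $f$ with $\beta_1+\beta_2=\alpha$, and put $\gamma=\del\beta_1=-\del\beta_2$. Their contribution to the trace is
$$\int_L\Big(-\delta\big(a(x)\,a'(x+\gamma)\big)+\delta\big(a'(x)\,a(x-\gamma)\big)\Big).$$
Since $a'$ is even, the two products differ by the translation of $x$ by $\gamma\in\Z^n$. After applying $\delta$ they are periodic, so they cancel.
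\end{proof}

\subsection{Maurer-Cartan elements}
Write $\tm_+(e^u)=\tm(e^u)-Du$. Each coefficient of $\tm_+(e^u)$ depends only on coefficients of $u$ of strictly smaller area. So for every odd $b\in\cA_+$ there is a unique odd $u=u(b)\in\cA_+$ such that
\begin{equation}\label{eq:u}
u=b-P\big(Db+\tm_+(e^u)\big).
\end{equation}

\begin{lem}\label{lem:mc}
One has $\tm(e^{u(b)})=0$, and $\tau(u(b))$ does not depend on $b$.
\end{lem}

\begin{proof}
Denote $w=Db+\tm_+(e^u)$ and $F=\tm(e^u)$. Then $F=w-DPw$, so $DF=Dw$ and $F=PDw=PDF$. Since $D_uF=0$, we get $F=-P(D_u-D)F$. The operator on the right strictly increases area, hence $F=0$.

The family $u_s=u(sb)$ is polynomial in $s$. Differentiating $\tm(e^{u_s})=0$ gives $D_{u_s}\dot u_s=0$. The complex $(\cA,D_{u_s})$ is acyclic, because it has a finite filtration whose associated graded complex is $(\cA,D)$. So $\dot u_s=D_{u_s}f_s$ for some even $f_s$, and $\tau(\dot u_s)=0$ by Lemma~\ref{lem:trace}. Therefore $\tau(u(b))=\tau(u(0))$.
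\end{proof}

\subsection{The sum over corners}
We now compute $\tau(u(0))$ geometrically. By \eqref{eq:u}, $u(0)=-Pw$ where $w=\tm_+(e^{-Pw})$. Iterating this equation expresses the coefficient of $q^\alpha$ in $w$ as a finite sum
$$w_\alpha=\sum_\Gamma w_\Gamma.$$
Here $\Gamma$ is a planar rooted tree. Each vertex $v$ has $k_v\ge0$ children and a class $\beta_v\in G_E$, with $k_v\ge2$ if $\beta_v=0$, and $\sum\beta_v=\alpha$. The term $w_\Gamma$ is the composition obtained by placing $\tm_{k_v,\beta_v}$ at each vertex and $-P$ on each edge. We keep the trees in which some vertex has $\beta_v=0$ and $k_v\ge3$, although $w_\Gamma=0$ for them.

By \ref{F2}, the same trees index the corners $\M_\Gamma$ of $\M_1(\alpha)$. The one-vertex tree gives $\M_1(\alpha)$ itself, the root is the component with the marked point, and the edges are the boundary nodes. The boundary of a nodal disk passes twice through the node $e$. Let
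$$y_e\colon\widetilde\M_\Gamma\to\R^n$$
be the midpoint of the two corresponding points on the lifted boundary. If the subtree above $e$ has total class $\beta$ and is entered at $x$, it is left at $x+\del\beta$. So $y_e=x+\frac12\del\beta$ is the point used in the definition of $P$. Orient $\M_\Gamma$ as a fibre product. By Fubini's formula,
$$w_\Gamma=(x_0)_!\,\Theta_\Gamma,\qquad\Theta_\Gamma=\pm\prod_ep(y_e)\in A(\M_\Gamma),$$
where the order of the factors and the sign are those produced by composing the formulas \eqref{eq:lift}. Define
$$I\colon A(\M_1(\alpha))\to A,\qquad I(\nu)=\sum_\Gamma(x_0)_!\big(\nu|_{\M_\Gamma}\cdot\Theta_\Gamma\big).$$

\begin{lem}\label{lem:chain}
The map $I$ commutes with $D$.
\end{lem}

\begin{proof}
For an edge $e$ of $\Gamma$, let $w_{\Gamma,e}$ be the composition in which $-P$ on $e$ is replaced by the identity. As above, it is the push-forward from $\M_\Gamma$ of a form $\Theta_{\Gamma,e}=\pm\prod_{e'\ne e}p(y_{e'})$.

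In $w_\Gamma$, the inputs of the root operation have the form $a_i=-Pw_i$ and are odd. For odd inputs the $A_\infty$ relation reads
$$D\tm(a_1,\ldots,a_k)=-\sum_i\tm(\ldots,Da_i,\ldots)-\sum\tm(\ldots,\tm(\ldots),\ldots),$$
where the last sum runs over boundary faces. Also $-Da_i=w_i+(-P)Dw_i$. By induction on the tree, we obtain
\begin{equation}\label{eq:tree}
Dw_\Gamma=\sum_{e\in\Gamma}w_{\Gamma,e}-\sum_{(\Gamma',e)\,:\ \Gamma'/e=\Gamma}w_{\Gamma',e},
\end{equation}
where $\Gamma'/e$ is the tree with $e$ contracted.

By \ref{F3}, this is Stokes' formula for $(x_0)_!\Theta_\Gamma$, term by term. The first sum comes from the derivative of the integrand, $D\Theta_\Gamma=\sum_e\Theta_{\Gamma,e}$, and the term $-w_{\Gamma',e}$ comes from the face $\M_{\Gamma'}\subset\del\M_\Gamma$. These identifications are statements about orientations and parities. They hold for the integrands, regardless of the values of the integrals.

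Now apply \eqref{eq:stokes} to $\nu\,\Theta_\Gamma$. There is one new term, $(x_0)_!(D\nu\cdot\Theta_\Gamma)$. Every other term is a term of \eqref{eq:tree} with its integrand multiplied on the left by the same factor $(-1)^{|\nu|}\nu$. In the sum over $\Gamma$, each pair $(\Gamma,e)$ occurs once with each sign. Only the new terms survive, so $DI(\nu)=I(D\nu)$.
\end{proof}

\begin{lem}\label{lem:zero}
One has $\tau(u(0))=0$.
\end{lem}

\begin{proof}
Since $\del\alpha=0$, the boundary of a disk in $\M_0(\alpha)$ lifts to a closed loop in $\R^n$, possibly constant. A lift is determined by its image, because no non-zero translation preserves a compact set. So the lifts form a principal $\Z^n$-cover $\widetilde\M_0(\alpha)$, on whose fibres the automorphisms of disks act trivially. Its pull-back to $\M_1(\alpha)$ is $\widetilde\M_1(\alpha)$.

Choose a partition of unity $\chi_j$ on $\M_0(\alpha)$ subordinate to open sets over which this cover is trivial. As for the perturbations in \ref{F1}, we use functions whose dependence on the neck lengths decays exponentially, so that their pull-backs under the forgetful map are smooth. A trivialisation is a locally constant equivariant map $c_j$ to $\Z^n$. Then $\sum\chi_jc_j$ is an equivariant map $\widetilde\M_0(\alpha)\to\R^n$. Its pull-back
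$$c\colon\widetilde\M_1(\alpha)\to\R^n$$
is a centre which does not depend on the marked point.

By \eqref{eq:p}, $D\big(p(c)\,p(x_0)\big)=p(x_0)-p(c)$. The coefficient of $q^\alpha$ in $u(0)$ is $-p\,w_\alpha=-I(p(x_0))$. By Lemma~\ref{lem:chain} and the identity $\tau\circ D=0$,
$$-\tau(u(0))=\int_L\delta I(p(x_0))=\int_L\delta I(p(c))=\sum_\Gamma\pm\int_{\M_\Gamma}\delta\big(p(c)\,\Theta_\Gamma\big).$$
We show that each summand vanishes. Let the root of $\Gamma$ have $k$ children and class $\beta$.

Suppose $(k,\beta)\ne(2,0)$. Then the root component stays stable when the marked point is forgotten, which replaces the factor $\M_{k+1}(\beta)$ of $\M_\Gamma$ by $\M_k(\beta)$. The cover, the centre $c$ and all the midpoints $y_e$ are defined by the unmarked nodal disk. So the integrand is pulled back under this forgetful map, and the integral vanishes by \ref{F1}.

Suppose $(k,\beta)=(2,0)$. The two subtrees attached to the constant root component have boundary classes $\gamma$ and $-\gamma$. The midpoints for the two edges at the root are $x_0+\frac12\gamma$ and $(x_0+\gamma)-\frac12\gamma$. They coincide, so $\Theta_\Gamma=0$ because $p^2=0$.
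\end{proof}

\subsection{Conclusion of proof}
\begin{proof}[Proof of Theorem~\ref{th:bdry}]
Take the element $b$ from Lemma~\ref{lem:ob}, and view it in $\cA_+$. By \eqref{eq:lead}, $P\,m(e^b)$ only has terms of area $E$. Subtracting it from $b$ does not change $\tm_+(e^b)$ in the truncated algebra, so the solution of \eqref{eq:u} is
$$u(b)=b-P\,m(e^b).$$
We have $\tau(b)=0$ because $b$ does not involve $\eta$. By Lemmas~\ref{lem:mc} and~\ref{lem:zero},
$$0=-\tau(u(b))=\int_L\delta(p\,\ob_\alpha)=\sum_{j\ge0}\int_L\kappa^j\wedge\ob_\alpha.$$
The coefficient of $\zeta_{i_1}\cdots\zeta_{i_j}$ on the right is $\pm j!\int_Ldx^{i_1}\wedge\cdots\wedge dx^{i_j}\wedge\ob_\alpha$. These forms span $H^*(L;\R)$, so $\ob_\alpha=0$ by Poincar\'e duality.
\end{proof}

\section{A minimum principle}

\subsection{Slopes of $\Psi$}
We can now prove Theorem~\ref{th:C}.

\begin{thm}\label{th:slope}
If a Lagrangian torus $L$ is not undeformed, then $\Psi(L)<+\infty$ and there are non-zero classes $\gamma_1,\ldots,\gamma_l\in H_1(L;\Z)$, $l\ge1$, such that
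$$\Psi(L_s)=\Psi(L)+\min_i\ \ff_s\cdot\gamma_i$$
for every smooth family of Lagrangian tori with $L_0=L$ and all sufficiently small $s$.
\end{thm}

\begin{proof}
Finiteness is Lemma~\ref{lem:hkr}. Let the $\gamma_i$ be the boundaries of the leading classes, and apply Proposition~\ref{prop:trick}(iii) and Theorem~\ref{th:bdry}.
\end{proof}

The next statement is the flux bound of \cite[Theorem~5.5]{STV}, with the additional information that $\gamma\neq0$.

\begin{cor}\label{cor:flux}
If $L$ is not undeformed, there is a non-zero class $\gamma\in H_1(L;\Z)$ such that every star-isotopy from $L$ to a torus $L'$, with total flux $\ff$, satisfies
$$0<\Psi(L')\le\Psi(L)+\ff\cdot\gamma.$$
\end{cor}

\begin{proof}
By Proposition~\ref{prop:trick}, along the star-isotopy $\Psi$ is finite and is locally the minimum of finitely many affine functions. Hence it is concave. Its initial slope is at most $\ff\cdot\gamma_1$, so we can take $\gamma=\gamma_1$.
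\end{proof}

\subsection{Balanced collections}
Below, a \emph{closed half-space} in $H^1(L;\R)$ is a set $\{\ff:\ff\cdot\gamma\ge0\}$ with $\gamma\ne0$.

\begin{dfn}
A finite collection $\cS$ of Lagrangian tori is \emph{balanced} if for each $L\in\cS$, the fluxes of the star-isotopies from $L$ to members of $\cS$ do not all lie in a closed half-space.
\end{dfn}

\begin{prop}\label{prop:bal}
All members of a balanced collection are undeformed.
\end{prop}

\begin{proof}
Otherwise, a member $L$ with the least value of $\Psi$ is not undeformed. Take $\gamma$ from Corollary~\ref{cor:flux}. There is a star-isotopy from $L$ to some $L'\in\cS$ with $\ff\cdot\gamma<0$. Then $\Psi(L')<\Psi(L)$, a contradiction.
\end{proof}

\subsection{Bases of fibrations}
The base $B^\circ$ of a smooth Lagrangian torus fibration has an affine structure given by flux. Affine segments in it define star-isotopies of fibres.

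\begin{dfn}\label{dfn:poly}
The base $B^\circ$ is \emph{polyhedral} if it is an open subset of a space $B$ covered by finitely many continuous maps from compact convex $n$-dimensional polytopes, such that each map sends the vertices and the interior of its polytope into $B^\circ$, and is affine on the interior.
\end{dfn}

The compact bases of the Gross-Siebert programme \cite{GS} have this form. The discriminant may be any closed subset of the codimension one skeleton which avoids the vertices. In particular it may be thickened within that skeleton, in the manner of \cite{CBM}. Nothing is assumed about the fibres over it.

\begin{thm}\label{th:fib}
Consider a smooth Lagrangian torus fibration on an open subset of a closed symplectic manifold, with connected base $B^\circ$. All fibres are undeformed if $B^\circ$ is polyhedral, or if the directions of the complete affine rays from some point of $B^\circ$ do not lie in a closed half-space.
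\end{thm}

\begin{proof}
Suppose some fibre is not undeformed. By Proposition~\ref{prop:trick}, none is, and $\Psi$ is a finite continuous function on $B^\circ$, concave on affine segments. By Theorem~\ref{th:slope}, it has no local minimum.

In the polyhedral case, let $\mu$ be the least value of $\Psi$ at the vertices. An interior point of a polytope is a convex combination of interior points arbitrarily close to the vertices. By concavity and continuity, $\Psi\ge\mu$ on the interiors. Their images are dense, so $\Psi\ge\mu$ on $B^\circ$. Thus $\Psi$ attains its minimum, a contradiction.

In the second case, apply Corollary~\ref{cor:flux} to the fibre over the given point. A complete ray with direction $\ff$ gives star-isotopies of flux $s\ff$ for all $s>0$, so $\ff\cdot\gamma\ge0$. This contradicts the assumption.
\end{proof}

\section{Maximal degenerations}\label{sec:deg}

In this section we show that every maximal degeneration contains a balanced collection of vanishing tori. The construction is a symplectic counterpart of the non-archimedean fibration along one-dimensional strata in \cite{NXY}. For a different construction of Lagrangian tori in degenerations, see \cite{FP}.

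\subsection{Minimal models}
A \emph{minimal model} of a maximal degeneration is an extension to a projective flat family $\cX\to S$ such that $\cX$ is $\Q$-factorial, the central fibre $X_0$ is reduced, the pair $(\cX,X_0)$ is divisorially log terminal, and $K_\cX$ is trivial. A \emph{stratum} is a connected component of an intersection of irreducible components of $X_0$. We quote the following results.

\begin{thm}\label{th:mmp}
Consider a maximal degeneration.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item A minimal model exists after a finite base change and shrinking $S$; see \cite{Fuj} and \cite[Theorem~1.13]{NXY}.
\item Its central fibre has a zero-dimensional stratum; see \cite[3.3.3, 4.2.4]{NX} and \cite[Section~2]{NXY}.
\item Near every stratum of dimension at most one, $\cX$ is smooth and $X_0$ has simple normal crossings; see \cite[Section~4]{NXY}.
\end{enumerate}
\end{thm}

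Recall that the zero-dimensional strata are called vertices. We call a one-dimensional stratum an \emph{edge} if it contains a vertex. At each vertex fix holomorphic coordinates with $t=z_0\cdots z_n$. The coordinate axes belong to the $n+1$ edges through that vertex.

\begin{lem}\label{lem:edge}
Each edge is a smooth rational curve containing exactly two vertices.
\end{lem}

\begin{proof}
An edge $C$ is a smooth compact curve by Theorem~\ref{th:mmp}(iii). Let $g$ be its genus and $l\ge1$ the number of vertices on it. Adjunction gives $2g-2+l=(K_\cX+X_0)\cdot C=0$.
\end{proof}

\begin{thm}\label{th:deg}
There is $\epsilon>0$ with the following property. Let $T\subset X_t$ be a vanishing torus \eqref{eq:van} with all $r_i<\epsilon$. Then $T$ is undeformed with respect to every symplectic form on $X_t$ which tames the complex structure and makes $T$ Lagrangian.
\end{thm}

By Proposition~\ref{prop:trick}(i), it is enough to prove this for one such form, which we construct next.

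\subsection{A symplectic model along the edges}
We use a standard interpolation lemma.

\begin{lem}\label{lem:glue}
Let $Z$ be a closed submanifold of an almost complex manifold, with a tubular neighbourhood $\pi\colon U\to Z$. Let $\omega$ be a closed taming form on the ambient manifold, and $\omega'$ a closed taming form on $U$ with the same pull-back to $Z$. Then there is a closed taming form which equals $\omega'$ near $Z$, and equals $\omega$ outside an arbitrarily small neighbourhood of $Z$. If $\omega=\omega'$ on $\pi^{-1}(V)$ for an open set $V\subset Z$, the new form equals $\omega$ there.
\end{lem}

\begin{proof}
Let $\varrho$ be a norm on the fibres of $\pi$. The radial homotopy formula gives $\omega'-\omega=d\lambda$, where $|\lambda|=O(\varrho)$ and $\lambda=0$ on $\pi^{-1}(V)$. Take a cutoff function $\chi(\varrho)$ with values in $[0,1]$ and small support, equal to $1$ near zero. By making it vary slowly in $\log\varrho$, we can make $|\varrho\chi'|$ as small as we like. Then
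$$\omega+d(\chi\lambda)=(1-\chi)\omega+\chi\omega'+d\chi\wedge\lambda$$
is tame, because the last term is uniformly small.
\end{proof}

Restrict $\cX$ to a small disk in $S$. A projective embedding gives a K\"ahler form on its smooth locus. Apply Lemma~\ref{lem:glue} to the vertices. We obtain a closed taming form $\omega$ which is standard in the coordinates $z_0,\ldots,z_n$ near each vertex.

Let $C$ be an edge with vertices $v,v'$, contained in the components $D_1,\ldots,D_n$ of $X_0$. At both vertices, number the coordinates so that $D_i=\{z_i=0\}$; then $z_0$ is a coordinate on $C$. Let $s_i$ be the canonical section of $\cO(D_i)$ near $C$. Define frames $e_i$ near the vertices by $s_i=z_ie_i$. The normal bundle of $C$ is $N=\bigoplus N_i$, where $N_i=\cO(D_i)|_C$.

\begin{lem}\label{lem:tube}
There is a diffeomorphism $(w_1,\ldots,w_n)$ from a neighbourhood of $C$ in $\cX$ to a neighbourhood of the zero section in $N$ with the following properties.
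\begin{enumerate}[label=(\roman*),leftmargin=*]
\item It is the identity on $C$, and its differential is complex linear along $C$.
\item Near each vertex it has base coordinate $z_0$, and $w_i=z_ie_i$.
\item One has $t=\sigma(w_1\otimes\cdots\otimes w_n)$ for a section $\sigma$ of $(N_1\otimes\cdots\otimes N_n)^*$ which vanishes only at $v$ and $v'$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a Hermitian metric near $C$ which is standard near the vertices, and let $\pi$ be the nearest point projection to $C$. Its fibres have complex tangent spaces along $C$, and near the vertices $\pi=z_0$. Choose connections on $\cO(D_i)$ for which the frames $e_i$ are parallel. Radial parallel transport identifies $\cO(D_i)$ with $\pi^*N_i$, and turns $s_i$ into a map $w_i$ to $N_i$ covering $\pi$. These maps satisfy (i) and (ii).

Consider the holomorphic section $\widetilde\sigma=t/(s_1\cdots s_n)$ of $\cO(-\sum D_i)$, and put $\sigma=\widetilde\sigma|_C$. Near the vertices, both $\widetilde\sigma$ and $\pi^*\sigma$ equal $z_0$ in our frames. Near the rest of $C$ neither of them vanishes, because $X_0$ is reduced. So $\widetilde\sigma=g\cdot\pi^*\sigma$ for a smooth function $g$ which equals $1$ on $C$ and near the vertices. Replacing $w_1$ by $gw_1$ achieves (iii) and preserves (i) and (ii).
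\end{proof}

Choose Hermitian metrics and unitary connections on the $N_i$ for which the frames $e_i$ are unit and parallel near the vertices. Let $\psi_i$ be the angular connection forms, and put $\mu_i=\frac12|w_i|^2$. The closed form
$$\omega_C=\pi^*(\omega|_C)+d\big(\textstyle\sum_i\mu_i\psi_i\big)$$
is invariant under the rotations of the $N_i$, and $\mu_i$ are their moment maps. Along $C$ it is the direct sum of $\omega|_C$ and the standard forms on the fibres, so it is tame near $C$ by Lemma~\ref{lem:tube}(i). Near the vertices it equals $\omega$.

Apply Lemma~\ref{lem:glue} to each edge. The modifications take place in thin tubes around the edges, away from the vertices, so they do not interfere with each other. From now on $\omega$ denotes the resulting closed taming form. It is standard near every vertex and equals $\omega_C$ near every edge $C$. Its restriction to each $X_t$, $t\ne0$, is a symplectic form taming the complex structure.

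\subsection{Star-isotopies along the edges}
Fix $t\ne0$ and put $r=|t|^{1/(n+1)}$. For each vertex $v$, let $L_v\subset X_t$ be the vanishing torus with $r_0=\cdots=r_n=r$. Denote $\theta_i=\arg z_i$. The classes $[d\theta_i]$ span $H^1(L_v;\R)$ and satisfy
\begin{equation}\label{eq:sum}
[d\theta_0]+\cdots+[d\theta_n]=0.
\end{equation}

\begin{lem}\label{lem:star}
Let $C$ be the edge which leaves $v$ along the $z_j$-axis, and $v'$ its other vertex. For small $t$, there is a star-isotopy in $(X_t,\omega)$ from $L_v$ to $L_{v'}$ whose flux is a positive multiple of $[d\theta_j]$.
\end{lem}

\begin{proof}
We may assume $j=0$. By Lemma~\ref{lem:edge}, removing from $C$ the disks $\{|z_0|<r\}$ at its two vertices leaves an annulus $C_t$. In the model $N$, consider
$$Y=\{\sigma(w_1\otimes\cdots\otimes w_n)=t,\ \ |w_1|=\cdots=|w_n|\}\cap\pi^{-1}(C_t).$$
For small $t$ we have $|\sigma|\ge r$ on $C_t$, hence $|w_i|\le r$ on $Y$. So $Y$ lies in the neighbourhood where $\omega=\omega_C$, and $Y\subset X_t$. It is a principal bundle over $C_t$ for the group $K\cong T^{n-1}$ of rotations with product one. Its boundary is $L_v\sqcup L_{v'}$.

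The group $K$ preserves $\omega_C$, and its moment map, with components $\mu_i-\mu_1$, vanishes on $Y$. So $\omega|_Y$ is the pull-back of a $2$-form $\omega_{red}$ on $C_t$. Since $Y$ has codimension $n-1$ in the symplectic manifold $X_t$, the kernel of $\omega|_Y$ has dimension at most $n-1$. Therefore $\omega_{red}$ is nowhere zero.

Foliate $C_t$ by circles $\ell_s$, $s\in[0,1]$, going from one boundary circle to the other, which are level sets of $|z_0|$ near both ends. Parametrise them so that the $\omega_{red}$-area between $\ell_0$ and $\ell_s$ is linear in $s$. Their preimages $L_s\subset Y$ are Lagrangian tori. The area swept by a loop in $L_0$ is the area between $\ell_0$ and $\ell_s$ times the degree of the loop over $\ell_0$. So $L_s$ is a star-isotopy, and its flux is a non-zero multiple of $[d\theta_0]$.

It remains to find the sign. For small $s$, the torus $L_s$ is a vanishing torus with $r_0>r>r_1=\cdots=r_n$. Near $v$ we have $\omega=d\big(\sum\frac12|z_i|^2d\theta_i\big)$, so by \eqref{eq:sum} the flux is
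$$\textstyle\sum_i\frac12(r_i^2-r^2)[d\theta_i]=\frac12(r_0^2-r_1^2)[d\theta_0].$$
The coefficient is positive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:deg}]
Choose $\epsilon$ so that $\omega$ is standard on the polydisks $\{|z_i|<\epsilon\}$, and Lemma~\ref{lem:star} holds for all edges when $|t|<\epsilon^{n+1}$. For a non-zero $\gamma\in H_1(L_v;\R)$, the numbers $[d\theta_j]\cdot\gamma$ are not all zero, and their sum is zero by \eqref{eq:sum}. So one of them is negative. By Lemma~\ref{lem:star}, the collection $\{L_v\}$ is balanced in $(X_t,\omega)$. By Proposition~\ref{prop:bal}, each $L_v$ is undeformed.

The vanishing tori at $v$ with all $r_i<\epsilon$ are Lagrangian for $\omega$. For fixed $t$ they form a connected family, since the set of parameters $(\log r_i)$ is convex, and this family contains $L_v$. The theorem follows from Proposition~\ref{prop:trick}(ii) and (i).
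\end{proof}

\subsection{Polarisations}
A polarisation is a relatively ample line bundle $\cH$ on the family over $S\setminus\{0\}$. It need not extend to an ample bundle on $\cX$, so one more step is needed to place the tori in its K\"ahler class.

\begin{cor}\label{cor:pol}
Let $X$ be a fibre of a maximal degeneration with polarisation $\cH$, and $\omega$ a K\"ahler form on $X$ in the class $c_1(\cH)$. Then $(X,\omega)$ contains an undeformed Lagrangian torus of Maslov class zero. Every torus Lagrangian isotopic to it is undeformed, is non-displaceable, and meets each of its transverse Hamiltonian images in at least $2^n$ points.
\end{cor}

\begin{proof}
By Moser's theorem, all fibres with all K\"ahler forms in the class $c_1(\cH)$ are symplectomorphic. So it suffices to find the torus for one fibre and one form, and we may pass to a minimal model over an affine curve $S$.

Take a vertex $v$, which exists by Theorem~\ref{th:mmp}(ii). Choose the coordinates $z_1,\ldots,z_n$ at $v$ to be rational functions on $\cX$, and put $z_0=t/(z_1\cdots z_n)$. For large $k$, the bundle $\cH^k$ is relatively very ample, and has a non-zero section $f_0$ such that the sections $f_i=z_if_0$, $1\le i\le n$, are regular over $S\setminus\{0\}$.

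Since $\cX$ is smooth at $v$, the bundle $\cH$ extends to a neighbourhood of $v$. In a trivialisation there, $t^af_0$ is a non-zero convergent power series in $z_0,\ldots,z_n$ for some integer $a$. Choose positive numbers $\lambda_0,\ldots,\lambda_n$, linearly independent over $\Q$ and with sum one. Let $T\subset X_t$ be the vanishing torus with $r_i=|t|^{\lambda_i}$. As $t\to0$, a single monomial of the power series dominates the sum of the others on $T$. Fix $t$ so small that $f_0$ has no zeros on $T$ and Theorem~\ref{th:deg} applies.

Let $g_j$ be a basis of $H^0(X_t,\cH^k)$. For $\varepsilon>0$, the form
$$\omega_\varepsilon=\frac{\sqrt{-1}}{2\pi k}\,\del\bar\del\log\Big(\sum_{i=0}^n|f_i|^2+\varepsilon\sum_j|g_j|^2\Big)$$
is K\"ahler and represents $c_1(\cH)$. On a fixed neighbourhood of $T$ in $X_t$, where $z_1,\ldots,z_n$ are coordinates and $f_0\neq 0$, we have
$$\omega_\varepsilon=\omega_0+\sqrt{-1}\,\del\bar\del\varphi_\varepsilon,\qquad\omega_0=\frac{\sqrt{-1}}{2\pi k}\,\del\bar\del\log\Big(1+\sum_{i=1}^n|z_i|^2\Big),$$
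with $\varphi_\varepsilon\to0$ smoothly as $\varepsilon\to0$. The form $\omega_0$ is K\"ahler and $T$ is Lagrangian for it. Let $\chi$ be a cutoff function supported in this neighbourhood and equal to $1$ near $T$. For small $\varepsilon$, the form $\omega_\varepsilon-\sqrt{-1}\,\del\bar\del(\chi\varphi_\varepsilon)$ is K\"ahler, represents $c_1(\cH)$, and makes $T$ Lagrangian. By Theorem~\ref{th:deg}, $T$ is undeformed for it.

Near $v$, the holomorphic volume form of $X_t$ is $d\log z_1\wedge\cdots\wedge d\log z_n$ times a nowhere vanishing holomorphic function on a polydisk in $\cX$. Its phase on $T$ therefore lifts to $\R$, so the Maslov class of $T$ vanishes.

Tori Lagrangian isotopic to $T$ are undeformed by Proposition~\ref{prop:trick}(ii). An undeformed torus has a bounding cochain whose Floer cohomology has rank $2^n$ over the Novikov field. The last two statements follow from the Hamiltonian invariance of Floer cohomology \cite[Theorem~G]{FO3}.
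\end{proof}

\end{document}
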